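# A short proof of the asymptotic formula for primes $a^2+c^4$

Claude

*Autonomous unpublished manuscript*

**Table of Contents**

1. Introduction and statement of results
2. Notation and classical tools
3. The linear forms
4. Pairs of primitive points
5. The bilinear form: Dilation
6. The bilinear form: Counting points
7. A large sieve with the Jacobi symbol
8. Estimation of the main term
9. Oscillation of convolutions
10. Proof of the theorem

## 1. Introduction and statement of results

Every prime $p\equiv1\pmod 4$ is the norm of a Gaussian prime $a+ib$, and it has been known since Hecke that these points are evenly spread over the plane. It is much harder to prescribe the arithmetic nature of a coordinate. Fouvry and Iwaniec [FoI] succeeded in taking $b$ prime. Friedlander and Iwaniec [FI1] then took $b$ to be a square, although only about $x^{3/4}$ integers up to $x$ have the shape $a^2+c^4$. Their proof fills 96 pages and rests on a companion paper [FI2], in which a sieve is built for the purpose. We give a short proof, which also yields a smaller error term.

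THEOREM 1. *For every $A>0$ and $x\geqslant2$,*

$$\sum\sum_{a^2+c^4\leqslant x}\Lambda(a^2+c^4)=\frac4\pi\,\kappa\,x^{3/4}\left\{1+O\big((\log x)^{-A}\big)\right\},\tag{1.1}$$

*the sum being over positive integers, with*

$$\kappa=\int_0^1(1-t^4)^{1/2}\,dt=\Gamma(\tfrac14)^2/6\sqrt{2\pi}.$$

Theorem 1 of [FI1] is (1.1) with relative error $O(\log\log x/\log x)$. In both results the implied constant is ineffective. The quantity $\kappa x^{3/4}$ is the area of the region of summation, and $4/\pi$ is the mean value of the von Mangoldt function on $\mathbb Z[i]$.

The method of [FI1] has been taken up several times. Heath-Brown and Li [HL] restricted $c$ to primes. They replaced the lattice point count by a theorem of Barban–Davenport–Halberstam type, but for the resulting main terms they drew on Sections 10–26 of [FI1]. Xiao [Xi] followed their route for general binary quadratic forms, recovering the theorem with its original error term. Merikoski [Me] obtained the order of magnitude for the primes $a^2+(c^2+1)^2$, where the main term is easier. We know of no earlier proof for $a^2+c^4$ which avoids a sieve, or which avoids summing the spin symbol of [FI1] over primes. The present proof needs neither, for two reasons.

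The first concerns the bilinear form in a factorization $a+ic^2=wz$. The estimate of [FI1] requires $|z|^2<x^{1/2}(\log x)^{-B}$, and a sieve is needed to pass over the remaining factorizations. This gap is the source of their error term. But $\operatorname{Im}wz$ is a square exactly when $\operatorname{Im}k^2wz$ is one. Hence a mean square over $w$ occurs many times inside the mean square over a larger region, and there it can be evaluated. A few lines in Section 5 close the gap in this way, after which a combinatorial identity is enough to detect primes.

The second concerns the spin $[r+is]=\left(\frac sr\right)$, against which the coefficient of $z$ must show cancellation. We arrange the identity so that this coefficient is always a convolution of two long sequences. One elementary bilinear estimate then replaces most of Sections 19–26 of [FI1].

There are smaller economies. The lattice point error is averaged over the residue class before it is estimated, and no elliptic integral occurs (Section 6). The basic bound for Jacobi-twisted sums comes from the ordinary large sieve (Section 7). A single reciprocity identity serves both to switch divisors and to factor the spin.

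Much of the framework is due to Friedlander and Iwaniec. From [FI1] we take the application of Cauchy's inequality in $\mathbb Z[i]$, Poisson summation modulo a determinant, the division of the main term into three ranges, the spin, Lemma 4.2 and its proof, the flipping and enlarging of moduli, and the use of Hölder's inequality in Lemma 9.3. Our dilation is a relative of their enlargement of moduli, and of the monotonicity arguments in [HB2] and [Yo]. Section 3 follows [FoI]. Comparison with a dense sequence on primitive points is as in [HL] and [Me], and the identity (10.2) is a case of Heath-Brown's [HB1]. All of these ingredients are proved below. Apart from textbook facts we assume only the three classical results stated in Section 2.

## 2. Notation and classical tools

Throughout, $x$ is large and

$$L=\log x,\qquad X=L^B,$$

where $B$ is a large constant. Exponents written as $O(1)$ never depend on $B$, so each factor $L^{O(1)}$ is less than any given positive power of $X$ once $B$ is large enough. Implied constants may depend on $B$, on an arbitrarily small $\varepsilon>0$, on an arbitrarily large $A$, and on the order of a derivative. We write $d\sim D$ for $D<d\leqslant2D$.

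The functions $\mu_G,\Lambda_G,\tau_G$ are the Möbius, von Mangoldt and divisor functions on the nonzero ideals of $\mathbb Z[i]$. We evaluate them at generators, and $*$ denotes convolution over ideals. A number $z=r+is$ is *primitive* if $(r,s)=1$. Put

$$\mathcal P=\{z:\ (z,\bar z)=1\},\qquad \mathcal H=\{r+is:\ r>0,\ r\text{ odd},\ s\text{ even}\}.$$

Thus $\mathcal P$ consists of the primitive numbers of odd norm, and each ideal of odd norm has exactly one generator in $\mathcal H$.

We weight the squares so that they have mean value one:

$$\mathfrak s(b)=\begin{cases}2c&\text{if }b=c^2,\ c\geqslant1,\\0&\text{otherwise.}\end{cases}$$

The mean value is the same on the multiples of a squarefree $g$, since

$$\sum_{b\leqslant y}\mathfrak s(gb)=\sum_{1\leqslant k\leqslant\sqrt{y/g}}2gk=y+O(\sqrt{gy}).\tag{2.1}$$

This sum is also at most $2y$.

We use the following three theorems.

*The large sieve* [IK, Theorem 7.7]. If the points $\theta_j$ are spaced by at least $\eta$ modulo one, and $(a_m)$ is supported on an interval of length $R\geqslant1$, then

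$$\sum_j\Big|\sum_ma_me(m\theta_j)\Big|^2\ll(R+\eta^{-1})\sum_m|a_m|^2.\tag{2.2}$$

*Mitsui's prime number theorem* ([Mi]; see the introduction of [Ka] for this form). Let $\mathcal C$ be a convex subset of the disc $|u|^2\leqslant U$, let $1\leqslant q\leqslant(\log U)^A$, and let $(u_0,q)=1$. Then, with $\varpi$ running over prime elements and $\Phi(q)=\#(\mathbb Z[i]/q)^\times$,

$$\sum_{\varpi\in\mathcal C,\ \varpi\equiv u_0\ (q)}\log|\varpi|^2=\frac{4\operatorname{area}\mathcal C}{\pi\Phi(q)}+O\big(U(\log U)^{-A}\big).\tag{2.3}$$

*Landau's estimate* [La]. We have

$$\sum_{|u|^2\leqslant U}\mu_G(u)\ll U(\log U)^{-A}.\tag{2.4}$$

The next two lemmas are standard.

LEMMA 2.1. *Uniformly for convex subsets $\mathcal C$ of the disc $|u|^2\leqslant U$, all $q\geqslant1$ and all $u_0$,*

$$\sum_{u\in\mathcal C,\ u\equiv u_0\ (q)}\mu_G(u)\ll U(\log U)^{-A}.$$

*Proof.* We may assume $q\leqslant(\log U)^A$, the bound being trivial otherwise. After extracting the factor $(u_0,q)$ from $u$ and splitting the cofactor into classes modulo $q$, we may also assume $(u_0,q)=1$. Call a quantity negligible if it is $O(U(\log U)^{-A'})$ for every $A'$.

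Put $P=\exp\sqrt{\log U}$. The $u$ with no prime factor of norm exceeding $P$ are negligible in number, by Rankin's bound. So are those having two such factors of equal norm. Write each remaining $u$ as $\varpi m$, with $\varpi$ the prime factor of largest norm, and sum over $\varpi$ by (2.3) and partial summation. Up to a negligible error our sum becomes $\int_{\mathcal C}F(|u|)\,du$, where $F$ depends only on $q$ and $U$.

Take for $\mathcal C$ a disc about the origin and sum over $u_0$. The restriction of $\mu_G$ to ideals prime to $q$ is the convolution of $\mu_G$ with the indicator of the divisors of $q^\infty$. Hence (2.4) shows that the integral over the disc is negligible. As $F(|u|)$ is radial, the lemma follows for sectors, and so for polar boxes. Finally, apart from $O(\eta U+\sqrt U)$ lattice points, any $\mathcal C$ is a union of $O(\eta^{-2})$ polar boxes. Take $\eta=(\log U)^{-A}$. □

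LEMMA 2.2. *For fixed $j\geqslant0$ and $y\geqslant2$,*

$$\sum_{0<|n|^2\leqslant y}\tau_G(n)^j\big(\mathfrak s(\operatorname{Im}n)+1\big)\ll y(\log y)^{O(1)}.$$

*Proof.* If $|n|^2>\sqrt y$, multiply prime factors of $n$ together until the norm first exceeds $\sqrt y$. This gives $n=m_1\varpi m_2$ with $|m_1|^2,|m_2|^2\leqslant\sqrt y$. So in every case $\tau_G(n)\leqslant2\tau_G(m)^2$ for some $m\mid n$ with $|m|^2\leqslant\sqrt y$. Let $d\leqslant\sqrt y$ be the least positive integer divisible by $m$. For fixed $b$, the condition $m\mid a+ib$ determines $a$ modulo $d$. Hence

$$\sum_a\tau_G(a+ib)^j\ll\sqrt y\sum_{d\leqslant\sqrt y}\tau_G(d)^{2j+1}d^{-1}\ll\sqrt y(\log y)^{O(1)},$$

because $\tau_G(d)\leqslant\tau(d)^2$. Now sum over $b$ using (2.1). □

## 3. The linear forms

PROPOSITION 3.1. *Let $g\leqslant X$ be squarefree and $1\leqslant D_0\leqslant x$. For each primitive $w$ with $|w|^2\leqslant D_0$, let $\Omega_w$ be a smooth function supported in the half-disc $|n|^2\leqslant x$, $\operatorname{Im}n>0$. Suppose its partial derivatives of order $j$ are $O(x^{\varepsilon-j/2})$ for all $j\geqslant0$ and $\varepsilon>0$, uniformly in $w$. Then*

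$$\sum_w\Big|\sum_{w\mid n,\ g\mid n}\Omega_w(n)\big(\mathfrak s(\operatorname{Im}n)-1\big)\Big|\ll x^{3/4+\varepsilon}+D_0^{1/2}x^{5/8+\varepsilon}.$$

*Proof.* Write $n=g(a+ib)$, $w'=w/(w,g)$ and $d=|w'|^2$. Since $w'$ is primitive, $\mathbb Z[i]/w'=\mathbb Z/d$. The condition $w\mid n$ therefore reads $a\equiv\nu b\pmod d$, where $\nu^2+1\equiv0\pmod d$. Each pair $(d,\nu)$ arises from $O(x^\varepsilon)$ values of $w$.

The fractions $\nu/d$ with $d\sim D$ are spaced by $1/3D$ modulo one. Indeed, for two distinct pairs the positive integer

$$(\nu_1d_2-\nu_2d_1)^2+(d_1-d_2)^2$$

is divisible by $d_1d_2$, while $(d_1-d_2)^2\leqslant\frac12d_1d_2$. In particular there are $O(D)$ such fractions.

Put $\sigma(b)=\mathfrak s(gb)-1$. By partial summation in $b$ it suffices to bound, for fixed $y\leqslant\sqrt x$ and $\frac12\leqslant D\leqslant D_0$,

$$\sum_{d\sim D}\sum_\nu\Big|\sum_{1\leqslant b\leqslant y}\sigma(b)\sum_{a\equiv\nu b\ (d)}F_{d,\nu}(a)\Big|,$$

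where $F_{d,\nu}$ is supported in $|a|\leqslant\sqrt x$ and $F_{d,\nu}^{(j)}\ll x^{\varepsilon-j/2}$. By Poisson's formula the sum over $a$ is

$$\sum_he\Big(\frac{h\nu b}d\Big)\int_{|t|\leqslant\sqrt x/D}F_{d,\nu}(td)\,e(-ht)\,dt.$$

The term $h=0$ contributes $O(x^{3/4+\varepsilon})$ by (2.1). The terms with $|h|>H=Dx^{\varepsilon-1/2}$ contribute $O(1)$, by repeated integration by parts. For some $t$ the rest contribute

$$\ll\frac{x^{1/2+\varepsilon}}D\sum_{d\sim D}\sum_\nu\Big|\sum_{0<|h|\leqslant H}\ \sum_{1\leqslant b\leqslant y}e(-ht)\sigma(b)e\Big(\frac{hb\nu}d\Big)\Big|.$$

Group the terms according to $hb$. The resulting sequence has length $O(Dx^\varepsilon)$, and the sum of its squared moduli is $\ll x^\varepsilon H\sum\sigma(b)^2\ll Dx^{1/4+\varepsilon}$. Cauchy's inequality and (2.2) bound the last display by $O(D^{1/2}x^{5/8+\varepsilon})$. □

## 4. Pairs of primitive points

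For primitive $z_1=r_1+is_1$ and $z_2=r_2+is_2$ in $\mathcal H$, put

$$\Delta=\Delta(z_1,z_2)=\operatorname{Im}\bar z_1z_2=r_1s_2-r_2s_1.$$

This vanishes only if $z_1=z_2$. Choose $z'$ with $\operatorname{Im}\bar z_1z'=1$. Then $z_2=\omega z_1+\Delta z'$ for a rational integer $\omega$, so that

$$z_2\equiv\omega z_1\pmod\Delta.\tag{4.1}$$

This congruence determines $\omega$ modulo $\Delta$, and $(\omega,\Delta)=1$. If $z_1\equiv z_2\pmod8$, then $8\mid\Delta$ and $\omega\equiv1\pmod8$. The letters $\Delta$ and $\omega$ keep this meaning in all sums over $z_1,z_2$.

LEMMA 4.1. *Let $1\leqslant q\leqslant N$. There are $O(N/q)$ pairs with $|z_1|^2,|z_2|^2\leqslant N$, $|\Delta|=q$ and a given $\omega$ modulo $q$. Hence there are $O(N)$ such pairs when $\omega$ is unrestricted.*

*Proof.* The vectors $(r_1,r_2)$ and $(s_1,s_2)$ form a basis of the lattice $t_2\equiv\omega t_1\pmod q$, which has determinant $q$. The longer vector of a basis determines the other in $O(1)$ ways. It is a primitive vector of this lattice, of length at most $\sqrt{2N}$. The directions of two such vectors differ by at least $q/2N$, so there are $O(N/q)$ of them. □

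Let $\chi_d(t)$ be the Jacobi symbol of $t$ modulo the odd part of $d$. It is completely multiplicative in $d$. The *spin* of $z=r+is\in\mathcal H$ is

$$[z]=\Big(\frac sr\Big).$$

It vanishes exactly when $z$ is not primitive.

LEMMA 4.2. *If $z_1,z_2\in\mathcal H$ are primitive, distinct and congruent modulo $8$, then*

$$\chi_{|\Delta|}(\omega)=[z_1][z_2].$$

*Proof.* Write $g=(r_1,r_2)$, $r_j=gt_j$ and $\Delta=g\Delta_0$, so that $\Delta_0=t_1s_2-t_2s_1$ is prime to $t_1t_2$. By (4.1), $\omega s_1\equiv s_2\pmod g$ and $\omega t_1\equiv t_2\pmod{\Delta_0}$. Hence $\chi_g(\omega)=\big(\frac{s_1s_2}g\big)$. Since $t_1,t_2$ are positive, odd and congruent modulo $8$, two applications of quadratic reciprocity give

$$\chi_{|\Delta_0|}(\omega)=\chi_{|\Delta_0|}(t_1t_2)=\Big(\frac{\Delta_0}{t_1t_2}\Big)=\Big(\frac{-t_2s_1}{t_1}\Big)\Big(\frac{t_1s_2}{t_2}\Big)=\Big(\frac{s_1}{t_1}\Big)\Big(\frac{s_2}{t_2}\Big).$$

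Multiply the two formulas. □

In particular, for such pairs,

$$\chi_d(\omega)=[z_1][z_2]\,\chi_\ell(\omega)\qquad\text{if }d\ell=|\Delta|.\tag{4.2}$$

## 5. The bilinear form: Dilation

We measure the bias of a finite sequence $\beta$ on $\mathcal H$ by

$$\|\beta\|_*=\sup\Big|\sum_{z\in\mathcal C,\ z\equiv z_0\ (q)}\beta_z[z]^j\Big|,\tag{5.1}$$

the supremum being over convex sets $\mathcal C$, all residue classes to all moduli $q\geqslant1$, and $j=0,1$. Restricting $\beta$ to a convex set or a residue class does not increase this quantity. If $h$ is a function of $|z|$ alone, or of $\arg z$ alone, partial summation therefore gives

$$\|h\beta\|_*\leqslant(\sup|h|+\operatorname{Var}h)\,\|\beta\|_*.\tag{5.2}$$

Let $\rho(n)$ be a smooth function of $\arg n$ such that

$$0\leqslant\rho\leqslant1,\qquad\rho^{(j)}\ll X^j,\qquad\rho(n)=0\ \text{ unless }\ X^{-1}\leqslant\arg n\leqslant\tfrac\pi2.\tag{5.3}$$

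In Sections 5–8 we suppose that

$$MN\asymp x,\qquad x^{0.3}\ll N\ll M,\tag{5.4}$$

and $\mathcal Z$ denotes the set of primitive $z\in\mathcal H$ with $\frac12N<|z|^2\leqslant N$ in a fixed class modulo $8$.

PROPOSITION 5.1. *Let $|\alpha_w|,|\beta_z|\leqslant1$, with $\alpha$ supported on primitive $w$ satisfying $\frac12M<|w|^2\leqslant M$, and $\beta$ supported on $\mathcal Z$. If $\|\beta\|_*\ll\delta N$, where $N^{-1}\leqslant\delta\leqslant1$, then*

$$\sum_w\sum_z\alpha_w\beta_z\,\rho(wz)\big(\mathfrak s(\operatorname{Im}wz)-1\big)\ll X^3\delta^{1/2000}x.$$

For every nonzero Gaussian integer $w$, primitive or not, put

$$S(w)=\sum_z\beta_z\,\rho(wz)\,\mathfrak s(\operatorname{Im}wz).$$

Fix a smooth $f\geqslant0$ with compact support in $\mathbb C\setminus\{0\}$, such that $f(w)\geqslant1$ for $\frac12\leqslant|w|^2\leqslant16$. In the next three sections we prove

PROPOSITION 5.2. *For $\beta$ as above and any $W\geqslant1$,*

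$$\mathcal D(W)=\sum_wf(w/W)|S(w)|^2\ll X^5\big(\delta^{1/420}W^2N^2+WN^{5/2}\big)+(W^2N)^{5/4+\varepsilon}.$$

*Deduction of Proposition 5.1.* By (5.2) the term $-1$ contributes $O(X\delta x)$. There remains $\mathcal B=\sum\alpha_wS(w)$. For every positive integer $k$ we have $\mathfrak s(k^2b)=k\mathfrak s(b)$, and so

$$S(k^2w)=kS(w).\tag{5.5}$$

The points $k^2w$ with $w$ primitive are all distinct. Let $K\geqslant1$. Applying Cauchy's inequality and then summing over $k\sim K$, we get

$$|\mathcal B|^2\ll M\sum_{\alpha_w\neq0}|S(w)|^2\ll MK^{-3}\,\mathcal D\big(K^2\sqrt M\big).$$

By Proposition 5.2,

$$|\mathcal B|^2\ll X^5x^2\Big\{K\delta^{1/420}+K^{-1}(N/M)^{1/2}+K^2x^{1/4+\varepsilon}N^{-1}\Big\}.$$

Take $K=\delta^{-1/840}\leqslant x^{1/840}$. By (5.4) each term in braces is $O(K^{-1})$. □

*Remark.* For $K=1$ the second term saves nothing when $M\asymp N$. The dilation gains a factor $K$ there and loses the same factor in the first term, where any power of $\log x$ can be spared.

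## 6. The bilinear form: Counting points

Expand the square in $\mathcal D(W)$. The terms with $z_1=z_2$ contribute

$$\ll\sum_{0<|n|^2\ll W^2N}\tau_G(n)\,\mathfrak s(\operatorname{Im}n)^2\ll(W^2N)^{5/4+\varepsilon}.\tag{6.1}$$

Fix $z_1\neq z_2$ in $\mathcal Z$. Put $q=|\Delta|\leqslant N$ and

$$F(w)=f(w/W)\rho(wz_1)\rho(wz_2).$$

The linear map $w\mapsto(b_1,b_2)=(\operatorname{Im}wz_1,\operatorname{Im}wz_2)$ has determinant $\pm q$ and inverse $w=(b_2\bar z_1-b_1\bar z_2)/\Delta$. By (4.1) it takes $\mathbb Z[i]$ into the lattice $b_2\equiv\omega b_1\pmod q$. That lattice has index $q$, so it is the whole image. For $c_1,c_2>0$ put

$$\Psi(c_1,c_2)=4c_1c_2\,F\big((c_2^2\bar z_1-c_1^2\bar z_2)/\Delta\big),$$

and let $\Psi=0$ elsewhere. By Poisson's formula

$$\sum_wF(w)\mathfrak s(b_1)\mathfrak s(b_2)=\sum_{c_2^2\equiv\omega c_1^2\ (q)}\Psi(c_1,c_2)=\frac1{q^2}\sum_{h\in\mathbb Z^2}\hat\Psi\Big(\frac hq\Big)G(h;\omega,q),\tag{6.2}$$

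where

$$G(h;\omega,q)=\sum_{\substack{c\in(\mathbb Z/q)^2\\c_2^2\equiv\omega c_1^2}}e\Big(\frac{h\cdot c}q\Big).$$

LEMMA 6.1. *We have $\hat\Psi(0)=q\int F(w)\,dw$. With $H=W^{-1/2}N^{3/4}$,*

$$\hat\Psi(h/q)\ll X^4qW^2(1+|h|/H)^{-3}.$$

*Proof.* The first statement follows from $4c_1c_2\,dc_1dc_2=db_1db_2=q\,dw$. Put $C^2=W\sqrt N$, so that $H=N/C$ and $1/C\leqslant H/q$. By (5.3) we have $C^2/X\ll c_j^2\ll C^2$ on the support of $\Psi$. Hence $\Psi$ is smooth, and its support has area $O(XqW^2/C^2)$.

On the support, the first derivatives of $w/W$ with respect to $c_1,c_2$ are $O(H/q)$, and the second derivatives are $O(H/qC)=O(H^2/q^2)$. The derivatives of $\Psi$ of order $j$ are therefore $O(C^2(XH/q)^j)$. Use the trivial estimate if $|h|\leqslant H$, and integrate by parts three times otherwise. □

LEMMA 6.2. *Write $q=q_1q_2^2$ with $q_1$ squarefree. For all $h$,*

$$\sum_{\omega\ (q)}|G(h;\omega,q)|\leqslant q\,q_2\,\tau(q)^3(h_1,h_2,q).$$

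*Proof.* The solutions $c$ are permuted by multiplication by units modulo $q$. Averaging over the units produces a Ramanujan sum, whence $|G|\leqslant\varphi(q)^{-1}\sum_c(h\cdot c,q)$.

If $(c_1,c_2,q)=g$, then $c$ is a solution for at most $(g^2,q)\leqslant gq_2$ classes $\omega$. Also, $h\cdot c'\equiv0\pmod\ell$ holds for a proportion $(h_1,h_2,\ell)/\ell$ of all vectors $c'$. Thus

$$\sum_{c\equiv0\ (g)}(h\cdot c,q)=g\sum_{c'\ (q/g)}(h\cdot c',q/g)\leqslant\frac{q^2}g\,\tau(q)(h_1,h_2,q).$$

Multiply by $gq_2$, sum over $g\mid q$, and use $q/\varphi(q)\leqslant\tau(q)$. □

For every $H>0$ we have $\sum_{h\neq0}(1+|h|/H)^{-3}\ll H^2$. Inserting the factor $(h_1,h_2,q)$ multiplies this bound by at most $\sum_{\ell\mid q}\ell^{-1}\leqslant\tau(q)$. Now group the pairs $z_1,z_2$ according to $q$ and $\omega$. By Lemmas 4.1, 6.1 and 6.2, the nonzero frequencies in (6.2) contribute to $\mathcal D(W)$ an amount

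$$\ll X^4NW^2H^2\sum_{q\leqslant N}\frac{\tau(q)^4}{q_1q_2}\ll X^4L^{O(1)}WN^{5/2}.\tag{6.3}$$

It remains to evaluate the zero frequency.

LEMMA 6.3. *If $(\omega,q)=1$ and $\omega\equiv1\pmod8$, then*

$$G(0;\omega,q)=q\sum_{d\mid q}\lambda(d)\chi_d(\omega),$$

*where $0\leqslant\lambda(d)\leqslant1$ and $\lambda(d)=\sum_{m\mid d}\lambda'(m)$ with $|\lambda'(m)|\leqslant4/m$.*

*Proof.* Let $g_d(a)=\sum_{c\,(d)}e(ac^2/d)$. Detecting the congruence by additive characters and reducing the fractions, we find

$$G(0;\omega,q)=q\sum_{d\mid q}d^{-2}\sum_{\substack{a\ (d)\\(a,d)=1}}g_d(a\omega)\overline{g_d(a)}.$$

Since $\omega$ is a square modulo every power of $2$, we have $g_d(a\omega)=\chi_d(\omega)g_d(a)$. Moreover $|g_d(a)|^2$ equals $d$, $0$ or $2d$ according as $d$ is odd, $2\,\|\,d$ or $4\mid d$. So the formula holds with $\lambda$ multiplicative, $\lambda(p^j)=1-1/p$ for odd $p$, $\lambda(2)=0$, and $\lambda(2^j)=1$ for $j\geqslant2$. On prime powers $\lambda'$ vanishes except for $\lambda'(p)=-1/p$ ($p$ odd), $\lambda'(2)=-1$ and $\lambda'(4)=1$. □

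For a sequence $\gamma$ on $\mathcal Z$ define

$$\mathcal M(\gamma)=\sum\sum_{z_1\neq z_2}\gamma_{z_1}\bar\gamma_{z_2}\sum_{d\mid\Delta}\lambda(d)\chi_d(\omega).\tag{6.4}$$

With $\beta^w_z=\beta_z\rho(wz)$, we have shown that

$$\mathcal D(W)=\int f(w/W)\,\mathcal M(\beta^w)\,dw+O\big(X^5WN^{5/2}+(W^2N)^{5/4+\varepsilon}\big).\tag{6.5}$$

## 7. A large sieve with the Jacobi symbol

A single modulus $d$ in (6.4) leads to the Hermitian form

$$Q_d(\gamma,\gamma')=\sum\sum_{\substack{z_1,z_2\in\mathcal Z\\d\mid\Delta}}\gamma_{z_1}\overline{\gamma'_{z_2}}\,\chi_d(\omega),\qquad Q_d(\gamma)=Q_d(\gamma,\gamma).$$

Here the diagonal is included, with $\omega=1$. The condition $d\mid\Delta$ says that $z_1,z_2$ define the same point of the projective line over $\mathbb Z/d$. Choose a representative $v$ of each such point, and write $z\equiv t_zv\pmod d$ for $z$ in its class. Then

$$Q_d(\gamma)=\sum_v\Big|\sum_{z\text{ in the class of }v}\gamma_z\chi_d(t_z)\Big|^2\geqslant0.\tag{7.1}$$

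Let $V(D)$ be the supremum of $\sum_{d\sim D}Q_d(\gamma)$ over all $\gamma$ with $|\gamma_z|\leqslant1$. By positivity, $\sum_{d\sim D}|Q_d(\gamma,\gamma')|\leqslant V(D)$ for any two such sequences.

PROPOSITION 7.1. *For $1\leqslant D\leqslant N$ and $E=\min(D,N/D)$ we have*

$$V(D)\ll N^2LE^{-1/60}.$$

We treat the small moduli first, and then reduce the others to them.

LEMMA 7.2. *If $\frac12\leqslant D\leqslant2\sqrt N$, then $V(D)\ll N^2\big(D^{-1/3}+DN^{\varepsilon-1/2}\big)$.*

*Proof.* For $\xi\in(\mathbb Q/\mathbb Z)^2$ put $\hat\gamma(\xi)=\sum\gamma_{r+is}\,e(r\xi_1+s\xi_2)$. We claim that

$$\sum_{\operatorname{ord}\xi\leqslant R}|\hat\gamma(\xi)|^2\ll\big(N+R^2\sqrt N\big)N\log2R\qquad(1\leqslant R\leqslant4\sqrt N).\tag{7.2}$$

(Compare [BB] for bounds of this shape.) Suppose $\xi_1$ has order $k\sim R_1$. Then $\xi_2$ has a denominator $km$ with $m\leqslant R/k$, so its possible values are spaced by $k/R^2$. Apply (2.2) first in $\xi_2$ and then in $\xi_1$. This gives the bound $(\sqrt N+R^2/R_1)(\sqrt N+R_1^2)N$, and summation over dyadic $R_1\leqslant R$ proves (7.2).

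By orthogonality,

$$Q_d(\gamma)=\frac1{d^2}\sum_{d\xi=0}\overline{\hat\gamma(\xi)}\sum_{\substack{t\ (d)\\(t,d)=1}}\chi_d(t)\hat\gamma(t\xi).$$

The $\xi$ of a given order $q$ contribute at most $d^{-1}\sum_{\operatorname{ord}\xi=q}|\hat\gamma(\xi)|^2$ in absolute value. For these $\xi$, the value $\hat\gamma(t\xi)$ depends only on $t$ modulo $q$. So the inner sum vanishes if some odd prime $p\nmid q$ divides $d$ to an odd power. The remaining $d$ have the form $qm_1m_2^2$ with $m_1\mid2q$, and at most $\tau(2q)(2D/q)^{1/2}$ of them satisfy $d\sim D$. Hence by (7.2)

$$\sum_{d\sim D}Q_d(\gamma)\ll D^{\varepsilon-1/2}\sum_{\operatorname{ord}\xi\leqslant2D}\frac{|\hat\gamma(\xi)|^2}{(\operatorname{ord}\xi)^{1/2}}\ll D^{2\varepsilon}\big(D^{-1/2}N^2+DN^{3/2}\big).\qquad\square$$

LEMMA 7.3. *If $\sqrt N\leqslant D\leqslant N$ and $E=N/D$, then $V(D)\ll N^2L\big(E^{-1/4}+EN^{\varepsilon-1/2}\big)$.*

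*Proof.* Fix a smooth $\psi\geqslant0$ supported in $[\frac12,3]$ and equal to $1$ on $[1,2]$. By (7.1) it suffices to bound $\sum_d\psi(d/D)Q_d(\gamma)$. The diagonal contributes $O(DN)=O(N^2/E)$. Put $\gamma^*_z=\gamma_z[z]$. By (4.2) the rest equals

$$\sum_{\ell\leqslant2E}\ \sum\sum_{\ell\mid\Delta}\gamma^*_{z_1}\overline{\gamma^*_{z_2}}\,\chi_\ell(\omega)\,\psi\Big(\frac{|\Delta|}{\ell D}\Big),$$

where the diagonal may be included since $\psi(0)=0$. The terms with $\ell\leqslant E^{3/4}$ have $0<|\Delta|\leqslant3NE^{-1/4}$. By Lemma 4.1 they contribute $O(N^2LE^{-1/4})$.

Now let $\ell\sim E_1$ with $E^{3/4}\leqslant E_1\leqslant2E$, and put $T=E/E_1$. Write $|\Delta|=Ne^t|\sin\theta|$, where $t=\log(|z_1z_2|/N)\in[-1,0]$ and $\theta=\arg z_2-\arg z_1$. Fix a smooth $\psi_1$ supported in $(-\pi,\pi)$ and equal to $1$ on $[-1,0]$. On $[-\pi,\pi]^2$ expand

$$\psi_1(t)\,\psi\big(E\ell^{-1}e^t|\sin\theta|\big)=\sum_j\sum_kc_{jk}(\ell)\,e^{ijt+ik\theta}.$$

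The left side is smooth and supported on a set of measure $O(1/T)$. Each derivative in $t$ costs $O(1)$ and each derivative in $\theta$ costs $O(T)$. Therefore

$$\max_{\ell\sim E_1}|c_{jk}(\ell)|\ll T^{-1}(1+j^2)^{-1}(1+k^2/T^2)^{-1},$$

and these maxima have sum $O(1)$. Each $e^{ijt+ik\theta}$ is a product of unimodular functions of $z_1$ and of $z_2$. Hence the range $\ell\sim E_1$ contributes $O(V(E_1))$. Apply Lemma 7.2 and sum over dyadic $E_1$. □

*Proof of Proposition 7.1.* The two lemmas suffice if $E\leqslant N^{0.49}$. Suppose then that $N^{0.49}<D<N^{0.51}$.

A projective class modulo $d$ splits into at most $k^2\prod_{p\mid k}(1+1/p)$ classes modulo $dk^2$. The characters $\chi_d$ and $\chi_{dk^2}$ agree on the units modulo $dk^2$. So Cauchy's inequality in (7.1) gives

$$Q_d(\gamma)\ll k^{2+\varepsilon}Q_{dk^2}(\gamma).$$

Sum over $d\sim D$ and average over $k\sim P=N^{0.02}$. An integer has $O(N^\varepsilon)$ representations as $dk^2$, whence

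$$V(D)\ll PN^\varepsilon\big\{V(DP^2)+V(2DP^2)+V(4DP^2)\big\}.$$

Here $N^{0.45}\leqslant N/DP^2\leqslant N^{0.47}$, so by Lemma 7.3 each term in braces is $O(N^{1.97+\varepsilon})$. Thus $V(D)\ll N^{1.99+\varepsilon}$, which is enough since $E\leqslant N^{1/2}$. □

## 8. Estimation of the main term

PROPOSITION 8.1. *If $|\gamma_z|\leqslant1$ on $\mathcal Z$ and $1\leqslant Y\leqslant\sqrt N$, then*

$$\mathcal M(\gamma)\ll N^2L^2Y^{-1/60}+Y^6N\|\gamma\|_*.$$

*Proof.* In the terms of (6.4) with $d\leqslant N/Y$ we restore the diagonal at a cost $O(N^2/Y)$. They then amount to at most $\sum_{d\leqslant N/Y}Q_d(\gamma)$. By Proposition 7.1 the moduli $Y<d\leqslant N/Y$ contribute $O(N^2LY^{-1/60})$. For $d\leqslant Y$, fix $z_2$ and split $z_1$ into classes modulo $d$. This gives $Q_d(\gamma)\ll d^2N\|\gamma\|_*$.

By (4.2) and Lemma 6.3, the terms with $d>N/Y$ sum to

$$\sum_{\ell<Y}\sum_m\lambda'(m)\sum\sum_{\substack{\ell m\mid\Delta\\|\Delta|>\ell N/Y}}\gamma_{z_1}[z_1]\,\bar\gamma_{z_2}[z_2]\,\chi_\ell(\omega).$$

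By Lemma 4.1 the part with $m>Y$ is $\ll Y^{-1}N\sum_{q\leqslant N}\tau_3(q)\ll N^2L^2/Y$. For $m\leqslant Y$, fix $z_2$ and split $z_1$ into classes modulo $\ell m$. The inequality for $|\Delta|$ confines $z_1$ to two half-planes, so the inner double sum is $O((\ell m)^2N\|\gamma\|_*)$. Summation over $\ell$ and $m$ finishes the proof. □

By (5.2) we have $\|\beta^w\|_*\ll X\delta N$. The choice $Y=\delta^{-1/7}$ gives $\mathcal M(\beta^w)\ll X\delta^{1/420}N^2$. Inserting this in (6.5) proves Proposition 5.2, and with it Proposition 5.1.

## 9. Oscillation of convolutions

We now supply sequences to which Proposition 5.1 applies.

PROPOSITION 9.1. *Let $U,V\geqslant x^{1/100}$ and $UV\leqslant x$. Let $h$ be a function supported on $[0,U]$ with total variation $O(1)$. Let $\gamma\ll L\tau_G$ be supported on ideals of norm at most $V$. Put*

$$\beta_z=\sum_{(u)(v)=(z)}\mu_G(u)h(|u|^2)\gamma(v)\qquad\text{for }z\in\mathcal H\cap\mathcal P,$$

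*and $\beta_z=0$ otherwise. Then $\|\beta\|_*\ll UVL^{-A}$ for every $A$.*

For $u\in\mathcal P$ we have $\mathbb Z[i]/\bar u=\mathbb Z/|u|^2$. Thus the Jacobi symbol modulo $|u|^2$ extends to a real character $\xi_u$ of $\mathbb Z[i]$ modulo $\bar u$. This is the Dirichlet symbol of [FI1].

LEMMA 9.2. *Fix $u\in\mathcal P$ and a class modulo $8$. There is a sign $\epsilon$ such that*

$$[uv]=\epsilon\,[v]\,\xi_u(v)$$

*for every $v\in\mathcal H\cap\mathcal P$ in this class with $uv\in\mathcal H$.*

*Proof.* If $(v,\bar u)\neq1$, both sides vanish. Otherwise $uv\in\mathcal P$. Take two distinct such numbers $v_1,v_2$, and put $\Delta=\Delta(v_1,v_2)$. The pair $uv_1,uv_2$ has determinant $|u|^2\Delta$. If $\omega$ belongs to this pair as in (4.1), then $v_2\equiv\omega v_1\pmod{\bar u\Delta}$. Lemma 4.2, applied to both pairs, gives

$$[uv_1][uv_2]=\chi_{|u|^2}(\omega)\,\chi_{|\Delta|}(\omega)=\xi_u(v_1)\xi_u(v_2)\,[v_1][v_2].\qquad\square$$

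LEMMA 9.3. *Let $U,V\geqslant1$, and let $k$ be a fixed positive integer with $V^k\geqslant U^6$. If $|a_u|,|b_v|\leqslant1$, then*

$$\Sigma=\sum_{\substack{u\in\mathcal P\\|u|^2\leqslant U}}\ \sum_{0<|v|^2\leqslant V}a_ub_v\xi_u(v)\ll(UV)^{1+\varepsilon}U^{-1/(2k)}.$$

*Proof.* By Hölder's inequality and the multiplicativity of $\xi_u$,

$$|\Sigma|^k\ll U^{k-1}V^\varepsilon\sum_{|n|^2\leqslant V^k}\Big|\sum_ua'_u\xi_u(n)\Big|$$

for some $|a'_u|\leqslant1$. Apply Cauchy's inequality in $n$ and expand the square.

The character $\xi_{u_1}\xi_{u_2}$ has period $m=|u_1u_2|^2\leqslant U^2$, and on $\mathbb Z$ it is the Jacobi symbol modulo $m$. Unless $m$ is a square it therefore has mean zero, and its sum over the disc is $O(mV^{k/2})$. There are $O(U^{1+\varepsilon})$ pairs for which $m$ is a square. Hence

$$|\Sigma|^k\ll U^{k-1}V^{k/2}\big(UV^k+U^4V^{k/2}\big)^{1/2}(UV)^\varepsilon\ll(UV)^{k+\varepsilon}U^{-1/2}.\qquad\square$$

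*Proof of Proposition 9.1.* Put $N=UV$, and let $A_1$ be large in terms of $A$. By Cauchy's inequality and Lemma 2.2, any $O(NL^{-A_1})$ points of the disc $|z|^2\leqslant N$ contribute $O(NL^{-A})$ to $\sum L\tau_G(z)^3$. This disposes of the moduli $q>L^{A_1}$ in (5.1).

After splitting the class, we may assume that $8\mid q\ll L^{A_1}$ and $z_0\equiv1\pmod2$. We may also assume that $\mathcal C$ lies in the half-disc $\operatorname{Re}z>0$, $|z|^2\leqslant N$. The sum to be estimated is then

$$\sum_{v\in\mathcal H}\gamma(v)\sum_{\substack{uv\in\mathcal C,\ uv\equiv z_0\ (q)\\uv\text{ primitive}}}\mu_G(u)h(|u|^2)[uv]^j.$$

Let $j=0$. Detect primitivity by $\sum_{g\mid uv}\mu(g)$, with $g$ running over positive integers. The terms with $g>L^{A_1}$ concern only $O(NL^{-A_1})$ points $uv$, so they may be discarded. For each other $g$ and each $v$, the variable $u$ runs over a convex set and over at most $(gq)^2$ classes modulo $gq$. Lemma 2.1 and partial summation give the required bound.

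Let $j=1$. We may restrict $u,v$ to $\mathcal P$ and then drop the primitivity of $uv$, which the spin detects. Put $\eta=x^{-10^{-6}}$. Split $u$ and $v$ into classes modulo $q$, and into squares of sides $\eta\sqrt U$ and $\eta\sqrt V$ respectively. If the product of two squares meets the boundary of $\mathcal C$, it lies within $O(\eta\sqrt N)$ of that boundary. Such pairs of squares contribute $O(\eta Nx^\varepsilon)$ altogether.

In each of the other $O(q^4\eta^{-4})$ nonempty pieces, no condition links $u$ and $v$. There $[uv]=\epsilon_u[v]\xi_u(v)$ by Lemma 9.2, and Lemma 9.3 applies with $k=600$. The total is

$$\ll Nx^\varepsilon\big(\eta+\eta^{-4}x^{-1/120000}\big)\ll\eta Nx^\varepsilon.\qquad\square$$

## 10. Proof of the theorem

Let $\rho$ satisfy (5.3). Let $\phi$ be smooth and supported in $[\frac12,1]$, with $0\leqslant\phi\leqslant1$ and $\phi^{(j)}\ll X^j$. Put

$$\Omega(n)=\rho(n)\phi(|n|^2/x),\qquad R(n)=\Omega(n)\big(\mathfrak s(\operatorname{Im}n)-1\big).$$

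PROPOSITION 10.1. *For every sufficiently large $B$,*

$$\sum_n\Lambda_G(n)R(n)\ll xX^{-1/3}.\tag{10.1}$$

We begin with the decomposition of $\Lambda_G$.

LEMMA 10.2. *For $\frac12x\leqslant|n|^2\leqslant x$, the function $\Lambda_G(n)$ is a sum of $O(L^6)$ terms of the following two kinds.*

(I) *A sum $\sum h_w(|n|^2/x)$ over the ideals $(w)$ dividing $n$ with $|w|^2\ll x^{0.74}$, where $h_w^{(j)}\ll L\tau_G(w)^4$ on $[\frac12,1]$ for all $j\geqslant0$.*

(II) *A convolution $\alpha*\beta$, where $\alpha,\beta\ll L\tau_G^2$ are supported on norms $\asymp M$ and $\asymp N$ satisfying (5.4), and the restriction of $\beta$ to $\mathcal H\cap\mathcal P$ has $\|\beta\|_*\ll NL^{-A}$ for every $A$.*

*Proof.* Fix a smooth $\psi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\mu_y(n)=\mu_G(n)\psi(|n|^2/y)$. The convolution $(\mu_G-\mu_y)*(\mu_G-\mu_y)*1$ vanishes on norms up to $y^2$. On those norms, therefore,

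$$\mu_G=2\mu_y-\mu_y*\mu_y*1.\tag{10.2}$$

Take $y=\sqrt x$ and convolve with the logarithm of the norm:

$$\Lambda_G=2\mu_y*\log-\ \mu_y*\mu_y*1*\log.$$

The first term is of kind (I). In the second, call the variables $m_1,m_2,n_1,n_2$. Split each of them dyadically by the weights $\psi_Y(n)=\psi(|n|^2/Y)-\psi(2|n|^2/Y)$. Let the sizes $Y$ be $M_1,M_2,N_1,N_2$. Their product is $\asymp x$, and by symmetry we may take $M_2\leqslant M_1\leqslant\sqrt x$.

If $N_1$ or $N_2$ exceeds $x^{0.3}$, the term is of kind (I).

If all four sizes are at most $x^{0.3}$, then all are $\gg x^{0.1}$. The smaller of $M_1N_1$ and $M_2N_2$, say $N=M_jN_j$, satisfies $x^{0.4}\ll N\ll x^{1/2}$. Let $\beta$ be the coefficient of $m_jn_j$. By Proposition 9.1 the term is of kind (II).

There remains the case $M_1>x^{0.3}$. Apply (10.2) to $\mu_G(m_1)$ with $y=2x^{1/4}$. The first term vanishes, so we obtain $m_1=m_3m_4n_3$. Split again, into sizes with $M_4\leqslant M_3\ll x^{1/4}$ and $M_3M_4N_3\asymp M_1$. If $N_3>x^{0.26}$, the term is of kind (I), with $w=n/n_3$. Otherwise $M_3\gg x^{0.02}$ and $M_4N_3\gg x^{0.05}$. The coefficient $\beta$ of $m_1=m_3\cdot m_4n_3$ is then $\psi_{M_1}$ times a convolution as in Proposition 9.1. By (5.2) the term is of kind (II). □

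*Proof of Proposition 10.1.* Apart from $O(x^{1/2+\varepsilon})$ numbers whose norm is $2$ or a higher power of a prime, every $n$ in (10.1) lies in $\mathcal P$. Restrict to $n\in\mathcal P$, at a cost $O(x^{3/4+\varepsilon})$, and insert Lemma 10.2. In terms of kind (I) we record that $w\in\mathcal P$. In terms of kind (II) we write $n=wz$ with $w\in\mathcal P$ and $z\in\mathcal H\cap\mathcal P$.

Next replace the condition that $n$ be primitive by the factor $\sum_{g\mid n,\,g\leqslant X}\mu(g)$. By (2.1) and the remark following it,

$$\sum_{g>X}\mu^2(g)\sum_{g\mid n}|R(n)|\ll\sum_{g>X}xg^{-2}\ll x/X.$$

So the replacement costs $O(xL^{O(1)}X^{-1/2})$, by Cauchy's inequality and Lemma 2.2.

In a term of kind (I), remove the condition that $n$ have odd norm by subtracting the multiples of $(1+i)w$. Both $w$ and $(1+i)w$ are primitive. Proposition 3.1 bounds all these terms by $O(x^{0.995+\varepsilon})$.

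In a term of kind (II) the norm of $n$ is automatically odd. Delete the $w$ with $|\alpha_w|>X$ and the $z$ with $|\beta_z|>X$. By Lemma 2.2 this costs $O(xL^{O(1)}X^{-1})$ in all. With $J=30000$, the truncated sequence $\beta'$ satisfies

$$\|\beta'\|_*\leqslant\|\beta\|_*+X^{-J-1}\sum_z|\beta_z|^{J+2}\ll NX^{-J},$$

by Lemmas 10.2 and 2.2, provided that $B$ is large.

For each $g\leqslant X$, split $w$ and $z$ into dyadic annuli and into classes modulo $8g$. This gives $O(X^5)$ sums, in each of which the condition $g\mid wz$ holds either always or never. Write

$$\phi(|wz|^2/x)=\int\tilde\phi(t)\,(|wz|^2/x)^{it}\,dt,\qquad\tilde\phi(t)\ll X^3(1+|t|)^{-3}.$$

By (5.2), Proposition 5.1 applies to each sum, with the coefficients $X^{-1}\alpha_w|w|^{2it}$ and $X^{-1}\beta'_z|z|^{2it}$ and with $\delta=\min\{1,(1+|t|)X^{-J}\}$. The terms of kind (II) therefore total

$$\ll L^6\cdot X^5\cdot X^3\cdot X^2\cdot X^{3-J/2000}\,x=L^6X^{-2}x.\qquad\square$$

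*Proof of Theorem 1.* Put $T=L^{2A+2}$. Let $\rho_0$ be a function of $\arg n$, supported in $[T^{-1},\frac\pi2]$. Let $\phi_0$ be supported in $[\frac12,1]$. Choose both smooth, with values in $[0,1]$, with $j$th derivatives $O(T^j)$, and equal to $1$ on these intervals except within $T^{-1}$ of the endpoints. For $\Omega_0(n)=\rho_0(n)\phi_0(|n|^2/x)$ we have

$$\frac{\Omega_0(n)}{2\sqrt{\operatorname{Im}n}}=T^{1/2}x^{-1/4}\,\Omega(n),$$

where $\Omega$ is formed from $\rho(n)=\rho_0(n)(2T\sin\arg n)^{-1/2}$ and $\phi(t)=\phi_0(t)(4t)^{-1/4}$. These weights are admissible in Proposition 10.1 if $X\geqslant T$. Taking $B$ large in terms of $A$, we obtain

$$\sum\sum_{a,c\geqslant1}\Lambda_G(a+ic^2)\,\Omega_0(a+ic^2)=\sum_n\Lambda_G(n)\frac{\Omega_0(n)}{2\sqrt{\operatorname{Im}n}}+O(x^{3/4}L^{-A}).$$

By (2.3) with $q=1$, and partial summation in polar coordinates, the right side equals

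$$\frac4\pi\iint_{a,c>0}\Omega_0(a+ic^2)\,da\,dc+O(x^{3/4}L^{-A}).$$

The weight $\Omega_0(a+ic^2)$ differs from the indicator of $\frac12x<a^2+c^4\leqslant x$ only where $c\ll x^{1/4}T^{-1/2}$, or $a\ll x^{1/2}T^{-1}$, or $a^2+c^4$ is within $x/T$ of $x$ or $\frac12x$. This set has area $O(x^{3/4}T^{-1/2})$ and contains $O(x^{3/4}T^{-1/2})$ integer points. Moreover $\Lambda_G(n)=\Lambda(|n|^2)$ for $|n|^2\leqslant x$, with $O(x^{1/2+\varepsilon})$ exceptions. Hence

$$\sum\sum_{x/2<a^2+c^4\leqslant x}\Lambda(a^2+c^4)=\frac4\pi\,\kappa\big(x^{3/4}-(x/2)^{3/4}\big)+O(x^{3/4}L^{-A}).$$

Sum this over $x,x/2,x/4,\dots$ down to $\sqrt x$, and estimate what is left trivially. This gives (1.1). □
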